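\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{Skewness correction in strong approximations for sums of multi-indexed random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We study how closely the rectangular partial sums of an i.i.d.\ array on $\{1,\dots,n\}^d$, $d\ge2$, with a finite exponential moment can follow a Brownian sheet. The answer is decided by the skewness. The sums can always be coupled, with the optimal error $O(\log n)$, to those of a standardized Poisson array with the same third moment. In particular, the Koml\'os--Major--Tusn\'ady rate holds in every dimension when the third moment is zero. Otherwise it fails, and the smallest error in Gaussian approximation is $(\log n)^{(d+1)/2+o(1)}$. The coupling replaces one variable at a time and is controlled by an exponential concentration inequality.

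\medskip
\noindent{\bf AMS 2020 subject classification:} 60F17, 60F15, 60G60

\noindent{\bf Keywords and phrases:} strong approximation, skewness correction, Brownian sheet, random fields, standardized Poisson distribution, Stein's method

\section{Introduction}

Let $X_1,X_2,\dots$ be i.i.d.\ with mean zero, variance one and a finite exponential moment. Koml\'os, Major and Tusn\'ady (1975, 1976) constructed the sequence together with a Brownian motion $B$ so that
\begin{equation}\label{kmt}
\max_{x\le n}\Big|\sum_{k\le x}X_k-B(x)\Big|=O(\log n)\quad\text{a.s.}
\end{equation}
By a theorem of B\'artfai (1966), $o(\log n)$ is impossible unless $X_1$ is normal.

Now let $k$ and $x$ run over $\N^d$ with the coordinatewise order, and let $B$ be a Brownian sheet. Does \eqref{kmt} survive, and if not, what replaces it? To our knowledge this has been open for every $d\ge2$. The dyadic construction was extended to arrays by Massart (1989) and Rio (1993). It gives $n^{(d-1)/2}$ up to logarithmic factors, which is the right order for sums over balls. For rectangles, with general $d$ and a general law, we know of no better published bound.

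We prove that for $d\ge2$ the rate $O(\log n)$ holds \emph{if and only if} the third moment $\gamma$ vanishes. For $\gamma\ne0$ we obtain the rate $(\log n)^{(d+1)/2}$ and show that it is optimal up to a power of $\log\log n$. The rate $O(\log n)$ is restored, for every law and in every dimension, once the Gaussian array is corrected for skewness.

Our starting point is an idea of Fang, Luo and Shao (2019). To approximate tail probabilities of sums of local statistics, they replaced the normal law by a standardized Poisson law $Z_\gamma$ with the correct third moment, which leaves a remainder of fourth order. Rio (2009) had used these laws in a related way. The following heuristic shows why one extra order matters here. Turning the sum over a box of volume $V$ into a normal variable moves it by an amount of order $|\gamma|$, whatever $V$ is. A point lies in about $(\log n)^d$ dyadic boxes, and their contributions accumulate. With three matching moments the amount drops to $V^{-1/2}$, which is summable over all the boxes.

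We realize this gain by Lindeberg replacement in lexicographic order. Each replacement is a transport map that uses the variables not yet replaced for smoothing, so no density or lattice assumption is needed. Several ingredients are borrowed. Transport along a continuity equation follows Otto and Villani (2000); see Ledoux, Nourdin and Peccati (2015) and Bonis (2020) for its use with Stein's method. Scales are grouped by volume as in Smolyak (1963). Our concentration inequality rests on the forward--backward martingale argument of Lyons and Zheng (1988). The test function for the lower bound is modelled on the Riesz products of Hal\'asz (1981).

Two neighbouring lines of work should be mentioned.
(a). For the uniform empirical process in the plane, Tusn\'ady (1977) obtained the error $(\log n)^2$ on the scale of counts, and Castelle (2009) improved it to $(\log n)^{3/2}$. The planar Poisson case of Theorem \ref{t2}(i) is essentially her result. In dimension $d$, Beck (1985) proved the lower bound $(\log n)^{(d-1)/2}$ for the empirical process.
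(b). For one-dimensional indices, Sakhanenko (1984) and Einmahl (1989) extended \eqref{kmt} to non-identical and vector summands, also with a preliminary smoothing. Chatterjee (2012) proved \eqref{kmt} for the simple random walk by Stein's method.

Section 2 contains the results and two applications. Section 3 builds the coupling and proves the concentration inequality. Section 4 completes the proofs.

\section{Main results}

\subsection{Rates of strong approximation}

Fix $d\ge2$ and write $[n]=\{1,\dots,n\}$. For arrays $y,y'$ indexed by $\N^d$, let
\[
Sy(x)=\sum_{k\le x}y_k,\qquad \Delta_n(y,y')=\max_{x\in[n]^d}|Sy(x)-Sy'(x)|.
\]
Let $X=(X_k)$ be an i.i.d.\ array such that, for some $t_0>0$,
\begin{equation}\label{ass}
EX_k=0,\qquad EX_k^2=1,\qquad Ee^{t_0|X_k|}<\infty,
\end{equation}
and put $\gamma=EX_k^3$. For $\gamma\neq0$ let $Z_\gamma=\gamma(Y-\gamma^{-2})$ with $Y\sim\mathrm{Poi}(\gamma^{-2})$, and let $Z_0$ be standard normal. The first three moments of $Z_\gamma$ are $0,1,\gamma$. A \emph{$Z_\gamma$-array} consists of independent copies of $Z_\gamma$. If $G$ is a $Z_0$-array, then $SG$ is a Brownian sheet observed on $\N^d$.

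\begin{theorem}\label{t1}
Assume \eqref{ass}. For each $n\ge2$, $X$ can be coupled with a $Z_\gamma$-array $X'$ so that, for every $A>0$,
\[
P\big(\Delta_n(X,X')>C\log n\big)\le n^{-A},
\]
where $C$ depends only on $A$, $d$ and the law of $X_k$. There is also a single coupling under which $\Delta_n(X,X')=O(\log n)$ a.s.
\end{theorem}

B\'artfai's theorem, applied along one axis, shows that $o(\log n)$ is impossible unless $X_k$ has the law of $Z_\gamma$. The next theorem gives the price of omitting the correction.

\begin{theorem}\label{t2}
Assume \eqref{ass} and $\gamma\ne0$. Let $G$ denote a $Z_0$-array.

\noindent{\rm(i)} Both conclusions of Theorem \ref{t1} hold with $G$ in place of $X'$ and $(\log n)^{(d+1)/2}$ in place of $\log n$.

\noindent{\rm(ii)} There are $c>0$ and $n_0$, depending only on $d$ and the law of $X_k$, such that every coupling of $X$ and $G$ satisfies
\[
P\Big(\Delta_n(X,G)\le c\,\frac{(\log n)^{(d+1)/2}}{(\log\log n)^{(d+2)/2}}\Big)\le n^{-1/2},\qquad n\ge n_0 .
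\]
\end{theorem}

Since $\Delta_n$ is nondecreasing, the Borel--Cantelli lemma along powers of two turns (ii) into an almost sure lower bound. This answers the question in the introduction.

\begin{corollary}
Let $d\ge2$ and assume \eqref{ass}. A coupling with a Brownian sheet $B$ such that $\max_{x\in[n]^d}|SX(x)-B(x)|=O(\log n)$ a.s.\ exists if and only if $EX_k^3=0$.
\end{corollary}

\begin{remark}
Theorem \ref{t1} has the exact order. Theorem \ref{t2} identifies the exponent $(d+1)/2$, but its two bounds differ by the factor $(\log\log n)^{(d+2)/2}$. We expect the upper bound to be sharp and do not prove this.
\end{remark}

\subsection{Applications}

\emph{Site percolation.} Declare each site open with probability $p\in(0,1)$, independently. The standardized indicators have $\gamma=(1-2p)/\sqrt{p(1-p)}$, and a sum over a box is a signed sum of $2^d$ values of $SX$. Hence for $p=1/2$ the centered numbers of open sites in all boxes of $[n]^d$ are simultaneously within $O(\log n)$ of a Gaussian white noise. For any other $p$ the best error is $(\log n)^{(d+1)/2+o(1)}$.

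\medskip\noindent
\emph{Comparison of two arrays.} Let $X$ and $\tilde X$ satisfy \eqref{ass} and have the same third moment. Couple both to one $Z_\gamma$-array. Then $\Delta_n(X,\tilde X)\le C\log n$ with probability at least $1-n^{-d}$. So the Prokhorov distance, for the maximum norm on $[n]^d$, between the laws of $n^{-d/2}SX$ and $n^{-d/2}S\tilde X$ is $O(n^{-d/2}\log n)$.

\section{Coupling and exponential concentration inequality}

In this section and in Section 4.1, $\nu$ and $\nu'$ are laws with mean $0$ and variance $2$ that integrate $e^{t_0|s|}$ for some $t_0>0$, and
\[
\nu'=N(0,1)*\nu'',\qquad \kappa=\int s^3\,d(\nu-\nu'),\qquad L=\log n,
\]
for some law $\nu''$. We take $n$ large. Constants $C,c$ may depend on $d,\nu,\nu'$. An estimate holds \emph{with high probability} (w.h.p.) if, for every $A>0$, it fails with probability at most $n^{-A}$ once $n$ and its constants are large enough in terms of $A$. All such estimates below are uniform in their indices, so polynomially many may be used together. The constructions do not depend on $A$.

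\subsection{Preliminaries}

A dyadic interval is a set $\{j2^a+1,\dots,(j+1)2^a\}$. For $k\in\N$, let $u_{k,0}$ be the unit mass at $k$. For $a\ge1$, let $u_{k,a}$ be the uniform distribution on the dyadic interval of length $2^a$ immediately to the right of the one containing $k$. These distributions increase stochastically with $a$.

For $k\in\N^d$, $a\in\{0,1,\dots\}^d$ and an integer $h\ge1$, write $|a|=\sum_ia_i$ and define the arrays
\[
f^h_{k,a}=\bigotimes_{i=1}^d\big(u_{k_i,ha_i}-u_{k_i,h(a_i+1)}\big),\qquad
w^h_{k,r}=\one_k-\sum_{|a|<r}f^h_{k,a}=\sum_{|a|\ge r}f^h_{k,a}.
\]
Here $\one_k$ is the unit mass at $k$, and the last equality follows by telescoping. The stochastic ordering gives the last two of the bounds
\begin{equation}\label{f1}
\|f^h_{k,a}\|_1\le2^d,\qquad \|f^h_{k,a}\|_\infty\le2^{-h|a|},\qquad Sf^h_{k,a}\ge0,\qquad \sum_aSf^h_{k,a}\le1 .
\end{equation}
Moreover,
\begin{equation}\label{f2}
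f^h_{k,a}(x)=Sf^h_{k,a}(x)=0\quad\text{unless } 0\le x_i-k_i<2^{h(a_i+1)+1}\text{ for all }i.
\end{equation}
For $r\ge1$, $w^h_{k,r}$ is supported on $\{x\ge k,\ x\ne k\}$. The array $f^h_{k,a}$ depends on $k$ only through the dyadic box with sides $2^{ha_i}$ containing $k$. We abbreviate $f_{k,a}=f^1_{k,a}$.

From now on take
\[
h=\Big\lceil\frac{\log_2L}{4d}\Big\rceil,\quad K=5d,\quad r_0=Kh-1,\quad r_1=\lceil2d\log_2n\rceil,
\]
so that $2^{r_0}\asymp L^{5/4}$. Put
\[
w_{k,r_0}=w^h_{k,K},\qquad w_{k,r}=w^1_{k,r}\ \ (r_0<r\le r_1),\qquad w_{k,r_1+1}=0,
\]
\[
\beta_r=r^d2^{-r/2},\qquad \delta_r=\sqrt L\,\beta_r,\qquad \delta=\delta_{r_0}\asymp L^{-1/8}(\log L)^d .
\]
By \eqref{f1}, $\|w_{k,r}\|_1\le Cr^d$ and $\|w_{k,r}\|_\infty\le Cr^d2^{-r}$. Hence
\begin{equation}\label{ww}
|\ip{w_{k,r}}{w_{k,r'}}|\le C\beta_r^2\qquad(r_0\le r,r'\le r_1).
\end{equation}
For $k\in[n]^d$ these arrays are supported in $\Lambda=[n+2^{r_1+2}]^d$.

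The scales removed from $w_{k,r_0}$ will be smoothed by an auxiliary noise. Let $\Psi(t)=\log\int e^{ts}d\nu(s)$. Since $\Psi''(0)=2$, we can fix $0<c_1\le t_0/4$ such that
\begin{equation}\label{Psi}
\Psi(t)-2\Psi(t/2)\ge t^2/4\qquad(|t|\le c_1).
\end{equation}
Let $c_0=c_1/(2K^d)$ and $V(s)=c_0\sqrt{L+s^2}$. Then
\begin{equation}\label{V}
|V'|\le c_0,\qquad 0\le V''\le c_0L^{-1/2},\qquad |V'''|\le 3c_0L^{-1}.
\end{equation}
Let $\cA_k=\{(a,f^h_{k,a}):|a|<K\}$ and $\cA=\bigcup_{k\in[n]^d}\cA_k$. Write $f_\alpha$ for the array in the pair $\alpha\in\cA$, and set $\cN(\eta)=\sum_\alpha\eta_\alpha f_\alpha$ for $\eta\in\R^{\cA}$.

\begin{lemma}\label{noise}
If the $\eta_\alpha$ are independent with density proportional to $e^{-V}$, then w.h.p.\ $\max_{x\in\Lambda}|S\cN(\eta)(x)|\le CL$.
\end{lemma}

\begin{proof}
By \eqref{f2}, at most $C2^{hd}\le CL^{1/4}$ of the numbers $Sf_\alpha(x)\in[0,1]$ are nonzero. Since $c_0|s|\le V(s)\le c_0(\sqrt L+|s|)$, we have $Ee^{c_0|\eta_\alpha|/2}\le2e^{c_0\sqrt L}$. So $E\exp(c_0|S\cN(\eta)(x)|/2)\le\exp(CL^{3/4})$. Apply Markov's inequality and a union bound.
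\end{proof}

\subsection{Replacement of one variable}

Fix $k\in[n]^d$ and drop it from the subscripts of $w_{k,r}$. Let $\Lambda_k$ consist of $\Lambda\setminus[n]^d$ and the sites of $[n]^d$ that follow $k$ lexicographically. Each $w_r$ is supported in $\Lambda_k$. For $y=(\xi,\eta)\in\R^{\Lambda_k}\times\R^{\cA}$, write $\ip{w_r}{y}=\ip{w_r}{\xi}$, and let $\pi$ be the probability density proportional to $e^{-U}$, where
\[
U(y)=\tfrac12\|\xi\|_2^2+\sum_\alpha V(\eta_\alpha).
\]
Define the vectors
\[
v=v_{r_0}=(w_{r_0},\one_{\cA_k}),\qquad v_r=(w_r,0)\ \ (r>r_0),\qquad e_r=v_r-v_{r+1}.
\]
The linear map $\iota(\xi,\eta)=\xi+\cN(\eta)$ satisfies $\iota(e_{r_1})=w_{r_1}$ and
\begin{equation}\label{iota}
\iota(v)=\one_k,\qquad \iota(e_{r_0})=\sum_{|a|\le r_0}f_{k,a},\qquad \iota(e_r)=\sum_{|a|=r}f_{k,a}\ \ (r_0<r<r_1).
\end{equation}
Let $M(y)=\partial_vU(y)$, and let $Q_r(y)$ be
\[
\ip{w_r}{y}^2+\ip{w_r}{y}\ip{w_{r+1}}{y}+\ip{w_{r+1}}{y}^2
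\]
minus its mean under $\pi$. For $0\le t\le1$ put
\[
\nu_t=(1-t)\nu'+t\nu,\qquad p_t(y)=\int\pi(y-sv)\,d\nu_t(s).
\]

\begin{proposition}\label{step}
There is a measurable map $Y_0\mapsto Y_1=Y_0+\sum_{r=r_0}^{r_1}D_re_r$ that carries $p_0$ to $p_1$ and has the following property. If $Y_0\sim p_0$, then w.h.p.
\begin{gather}
|M(Y_1)|\le c_1,\qquad |\ip{w_r}{Y_0}|\le C\delta_r\quad(r_0\le r\le r_1),\label{s0}\\
|D_{r_0}|\le C\big(M(Y_1)^2+|\kappa|\delta^2+\delta^3\big),\qquad
D_r=\frac\kappa6Q_r(Y_0)+O(\delta_r^3)\quad(r_0<r\le r_1).\label{s1}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Part I: The flow.} The functional $f\mapsto\int f\,d(\nu-\nu')-\frac\kappa6\int f'''d\nu_t$ annihilates cubic polynomials. By Taylor's formula, for $f$ with bounded derivatives it equals $\int f^{(4)}(u)k_t(u)\,du$, where
\[
k_t(u)=\frac16\int(s-u)_+^3\,d(\nu-\nu')(s)-\frac\kappa6\nu_t((u,\infty))\qquad(u>0),
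\]
with the reflected formula for $u<0$. In particular $|k_t(u)|\le Ce^{-t_0|u|}$. Taking $f(s)=\pi(y-sv)$ gives
\[
\partial_tp_t=-\frac\kappa6\partial_v^3p_t+\partial_v^4q_t,\qquad q_t(y)=\int\pi(y-uv)k_t(u)\,du .
\]
Let $P_{r,j}=\sum_{i=0}^j\partial_{v_r}^i\partial_{v_{r+1}}^{j-i}$. Telescoping gives $\partial_v^{j+1}=\sum_r\partial_{e_r}P_{r,j}$. Therefore
\[
\partial_tp_t+\operatorname{div}\Big(p_t\sum_rb_re_r\Big)=0,\qquad
b_r(t,y)=\frac{\frac\kappa6P_{r,2}p_t(y)-P_{r,3}q_t(y)}{p_t(y)} .
\]
With $d\omega_t=d\nu_t+|k_t(s)|\,ds$, \eqref{ww} and \eqref{V} imply
\begin{equation}\label{flux}
(1+|b_r|)\,p_t(y)\le C\int\big(1+|\ip{w_r}{y-sv}|+|\ip{w_{r+1}}{y-sv}|\big)^3\pi(y-sv)\,d\omega_t(s).
\end{equation}
So the velocity $\sum_rb_re_r$ is integrable against $p_t(y)\,dy\,dt$. It is also locally bounded and locally Lipschitz in $y$, uniformly in $t$. Under these conditions, the equation $\dot Y_t=\sum_rb_r(t,Y_t)e_r$ has a solution on $[0,1]$ for almost every $Y_0$, and $Y_0\sim p_0$ implies $Y_t\sim p_t$ (Ambrosio, Gigli and Savar\'e, 2008, Proposition 8.1.8). Set $D_r=\int_0^1b_r(t,Y_t)\,dt$.

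\smallskip
\emph{Part II: The velocity on a good set.} For a large constant $B$, let
\[
\Gamma=\{y:|\ip{w_r}{y}|\le B\delta_r\text{ for }r_0\le r\le r_1\}.
\]
On $\Gamma$ we have $|M|\le B\delta+c_1/2\le c_1$. For every $y$, since $0\le\partial_v^2U\le CL^{-1/2}$,
\begin{equation}\label{ratio}
\exp\big(sM(y)-Cs^2L^{-1/2}\big)\le\frac{\pi(y-sv)}{\pi(y)}\le\exp\big(sM(y)\big).
\end{equation}
Jensen's inequality yields $p_t\ge c\pi$. Hence for $y\in\Gamma$,
\begin{equation}\label{mix}
\int(1+|s|)^3\pi(y-sv)\,d\omega_t(s)\le Cp_t(y).
\end{equation}
Fix $y\in\Gamma$, and differentiate $U$ at $y-sv$ in the directions $v_r$ and $v_{r+1}$. If $r=r_0$, the derivatives of orders one, two and three are bounded by $C(|M(y)|+\delta)(1+|s|)$, $C\delta^2$ and $C\delta^3$. If $r>r_0$, the first derivatives are $\ip{w_r}{y}$ and $\ip{w_{r+1}}{y}$ up to $O(|s|\beta_r^2)$, the second are the inner products in \eqref{ww}, and the third vanish. Since $P_{r,2}\pi=Q_r\pi$ for $r>r_0$, \eqref{mix} gives, on $\Gamma$,
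\begin{equation}\label{b}
|b_{r_0}|\le C|\kappa|(|M|+\delta)^2+C(|M|+\delta)^3,\qquad b_r=\frac\kappa6Q_r+O(\delta_r^3)\quad(r>r_0).
\end{equation}

\smallskip
\emph{Part III: The complement.} Let $Y\sim\pi$. By \eqref{flux} and the Cauchy--Schwarz inequality,
\[
E\big(1+|b_r(t,Y_t)|\big)I(Y_t\notin\Gamma)\le C\int P(Y+sv\notin\Gamma)^{1/2}\,d\omega_t(s).
\]
If $|s|\le BL$, then $|s\ip{w_r}{v}|\le CB\delta_r^2\le B\delta_r/2$ for all $r$, so the probability is at most $2r_1e^{-cB^2L}$. Also $\omega_t(|s|>BL)\le Ce^{-t_0BL}$. Take $B$ large and apply Markov's inequality. Then w.h.p.\ $Y_0,Y_1\in\Gamma$ and, for all $r$,
\[
\int_0^1\big(1+|b_r(t,Y_t)|\big)I(Y_t\notin\Gamma)\,dt\le n^{-3d}\le C\delta_r^3 .
\]
On this event \eqref{s0} holds, and $\sum_r\int_0^1|b_r|\,dt\le C$ by \eqref{b}. By \eqref{ww} and \eqref{V}, it follows that $\ip{w_r}{Y_t-Y_0}=O(\beta_r^2)$ and $M(Y_t)-M(Y_1)=O(L^{-1/2})$ for all $t$. Integrating \eqref{b} proves \eqref{s1}.
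\end{proof}

\subsection{Exponential concentration inequality}

We now define the coupling. Start with three independent objects: a $Z_0$-array $G$ on $\Lambda$, an i.i.d.\ array $G''$ on $[n]^d$ with law $\nu''$ (zero elsewhere), and noise $\eta^0$ as in Lemma \ref{noise}. The initial \emph{state} is $(G,\eta^0)$. Visit the sites $k\in[n]^d$ in lexicographic order, and at each do the following.

\begin{enumerate}
\item Remove the coordinate at $k$ from the state and add $G''_k$ to it. Call the result $Z$, and call the remaining state $y$. Put $Y_{k,0}=y+Zv$.
\item Apply Proposition \ref{step} to obtain $Y_{k,1}=Y_{k,0}+\sum_rD_{k,r}e_r$.
\item Using fresh randomness, draw $X_k$ from the law $\pi(Y_{k,1}-sv)\,d\nu(s)/p_1(Y_{k,1})$. The new state is $Y_{k,1}-X_kv$.
\end{enumerate}

By induction, $y\sim\pi$ and $Z\sim\nu'$ are independent. So $Y_{k,0}\sim p_0$ and $Y_{k,1}\sim p_1$, and the pair formed by $X_k$ and the new state has law $\nu\otimes\pi$. Later steps use only the new state and independent randomness. Consequently,
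\begin{equation}\label{back}
X_k\text{ is independent of the new state and all later steps, taken jointly.}
\end{equation}
In particular, the $X_k$ are i.i.d.\ with law $\nu$.

Let $M_k=M(Y_{k,1})$. More than $L^{5/4}$ of the steps $D_{k,r_0}$ affect a given partial sum, so bounding them one at a time cannot give $O(L)$. We bound them jointly.

\begin{proposition}\label{conc}
For every fixed $\cK\subset[n]^d$ with $|\cK|\le L^{3/2}$, w.h.p.\ $\sum_{k\in\cK}M_k^2\le CL$.
\end{proposition}

\begin{proof}
Condition on everything generated before $X_k$ is drawn, and suppose $|M_k|\le c_1$. By \eqref{ratio}, and Jensen's inequality under the tilted law for the denominator, the conditional mean of $e^{-M_kX_k/2}$ is at most
\[
\frac{\int e^{sM_k/2}\,d\nu(s)}{\int e^{sM_k-Cs^2/\sqrt L}\,d\nu(s)}\le\exp\big(\Psi(M_k/2)-\Psi(M_k)+CL^{-1/2}\big).
\]
Removing the factors from last to first, we get $Ee^{F_1}\le1$, where
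\[
F_1=\sum_{k\in\cK}I(|M_k|\le c_1)\Big[-\tfrac12M_kX_k+\Psi(M_k)-\Psi(M_k/2)-CL^{-1/2}\Big].
\]
Let $m_k$ be the point of $[-c_1,c_1]$ nearest to $M(Y_{k,1}-X_kv)$. It is a function of the new state. Removing the factors from first to last with \eqref{back}, we get $Ee^{F_2}=1$, where
\[
F_2=\sum_{k\in\cK}\Big[\tfrac12m_kX_k-\Psi(m_k/2)\Big].
\]
If $|M_k|\le c_1$, then $|M_k-m_k|\le\theta_k:=\min(2c_1,C|X_k|L^{-1/2})$. Since $2c_1\le t_0/2$, we have $Ee^{(1+|X_k|)\theta_k}\le1+CL^{-1/2}$. So $F_3=\sum_{k\in\cK}(1+|X_k|)\theta_k$ satisfies $Ee^{F_3}\le e^{CL}$.

Thus w.h.p.\ $F_1,F_2,F_3\le CL$ and, by \eqref{s0}, $|M_k|\le c_1$ for all $k$. Then \eqref{Psi} gives
\[
\tfrac14\sum_{k\in\cK}M_k^2\le F_1+F_2+CF_3+C|\cK|L^{-1/2}\le CL.\qedhere
\]
\end{proof}

\section{Proofs of the main results}

Three lemmas are stated as they are needed and proved in Section 4.3.

\subsection{Proofs of Theorem \ref{t1} and Theorem \ref{t2}(i)}

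Consider the coupling of Section 3.3 after $j$ steps. Let $\eta^j$ be the noise. Let $W^j$ be the array on $\Lambda$ that equals $X_k$ at the visited sites, and the state coordinate plus $G''_k$ at the others. On $[n]^d$, $W^0$ is i.i.d.\ with law $\nu'$ and $W^{n^d}$ is i.i.d.\ with law $\nu$. We claim that w.h.p.
\begin{equation}\label{claim}
\Delta_n(W^{n^d},W^0)\le CL+C|\kappa|L^{(d+1)/2}.
\end{equation}

Because $\iota(v)=\one_k$, the step at $k$ changes $W^j+\cN(\eta^j)$ by exactly $\sum_rD_{k,r}\iota(e_r)$. With $s_{k,r}=S\iota(e_r)$, therefore,
\[
S(W^j-W^0)=S\cN(\eta^0-\eta^j)+\sum_{k\text{ visited}}\ \sum_{r=r_0}^{r_1}D_{k,r}s_{k,r}.
\]
By \eqref{f1}, \eqref{f2} and \eqref{iota}, $0\le s_{k,r}\le1$, and for each $x$ and $r<r_1$ at most $Cr^d2^r$ sites $k$ have $s_{k,r}(x)\ne0$. For $r=r_0$ this number is below $L^{3/2}$, so Proposition \ref{conc} applies to these sites. Lemma \ref{noise} applies to each $\eta^j$. The terms with $r=r_1$ add up to $O(n^d\delta_{r_1}^2)=o(1)$. Finally,
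\[
\sum_{r\ge r_0}r^d2^r\delta_r^3\le CL^{7/8}(\log L)^{4d},\qquad r^d2^r\delta_r^2=Lr^{3d}.
\]
So \eqref{s1} shows that w.h.p., for all $j$ and all $x\in\Lambda$,
\begin{equation}\label{exp}
S(W^j-W^0)(x)=\frac\kappa6\sum_{k\text{ visited}}\ \sum_{r_0<r<r_1}Q_{k,r}(Y_{k,0})s_{k,r}(x)+O\big(L+|\kappa|L(\log L)^{3d}\big).
\end{equation}
This proves \eqref{claim} when $\kappa=0$.

Suppose $\kappa\ne0$. By \eqref{s0}, $|Q_{k,r}(Y_{k,0})|\le C\delta_r^2$, so level $r$ contributes $O(Lr^{3d})$ to \eqref{exp}. This has two consequences. First, the levels below $r_2=\lceil(6d+4)\log_2L\rceil$ contribute $o(L^{3/2})$. Second, $|S(W^j-W^0)|\le CL^{3d+2}$ everywhere.

Each $f_{k,a}$ is a signed sum of $2^d$ uniform distributions on boxes of volume at least $2^{|a|}$. The second consequence therefore gives $|\ip{w_{k,r}}{W^j-W^0}|\le C\beta_r^2L^{3d+2}$. Since $w_{k,r}$ is supported on unvisited sites and $|Z|\le CL$ w.h.p., we obtain
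\[
\ip{w_{k,r}}{Y_{k,0}}=\ip{w_{k,r}}{G}+O(\beta_r^2L^{3d+2}).
\]
Both inner products are $O(\delta_r)$ w.h.p. So replacing $Q_{k,r}(Y_{k,0})$ by $Q_{k,r}(G)$ for $r\ge r_2$ changes \eqref{exp} by at most
\[
C\sum_{r\ge r_2}r^d2^r\delta_r\beta_r^2L^{3d+2}\le CL.
\]
What remains is a Gaussian quadratic form, and the next lemma completes the proof of \eqref{claim}.

\begin{lemma}\label{quad}
For each $x\in[n]^d$, w.h.p.
\[
\Big|\sum_{k\in[n]^d}\ \sum_{r_2\le r<r_1}Q_{k,r}(G)s_{k,r}(x)\Big|\le CL^{(d+1)/2}.
\]
\end{lemma}

For Theorem \ref{t1}, let $\nu''$ be the law of $Z_{2^{3/2}\gamma}$. Take for $\nu$ first the law of $\sqrt2X_k$ and then that of $\sqrt2Z_\gamma$. In both cases $\kappa=0$, and we glue the two couplings along $W^0$. For Theorem \ref{t2}(i), take $\nu''=N(0,1)$. Bounded $n$ is handled by enlarging $C$, and the arrays are extended independently outside $[n]^d$.

For the almost sure statements, take independent couplings for $n_i=2^{2^i}$, with errors $\Delta^{(i)}$. Use the $i$th on the shell $[n_i]^d\setminus[n_{i-1}]^d$. Then $\Delta_n\le2\sum_{i\le j}\Delta^{(i)}$ for $n\le n_j$. The Borel--Cantelli lemma and the geometric growth of $\log n_i$ finish the proof. \qed

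\subsection{Proof of Theorem \ref{t2}(ii)}

By Theorem \ref{t1} and gluing, we may assume that $X$ is a $Z_\gamma$-array, provided that we bound the probability by $o(n^{-1/2})$. We shall separate $X$ from $G$ by a test function that detects skewness on many scales at once.

Let $m$ be a large integer and $\rho=m^{-2d-3}$. Order $\{0,1\}^m$ lexicographically. A \emph{node} $I$ of depth $a\in\{0,\dots,m-1\}$ is a set of words with prescribed first $a$ digits. The gap between its lower and upper halves is a gap between two consecutive words, and each such gap belongs to exactly one node. Let $\chi_I$ be the indicator of the words above the gap of $I$.

A \emph{cell} is a product $R=I_1\times\dots\times I_d\subset\Omega:=(\{0,1\}^m)^d$. Its \emph{shape} $a$ is the vector of depths, and its \emph{level} is $|a|$. Put $\sigma_R=\rho^{|a|}$ and $\chi_R=\bigotimes_i\chi_{I_i}$, and let $\cR$ be the set of cells. For $z\in\R^{\cR}$ define
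\[
B_z=\sum_R\sigma_Rz_R\chi_R,\qquad \|z\|_*=\max_\Omega|B_z| .
\]
Taking a mixed difference across the gaps of $R$ shows that
\begin{equation}\label{coord}
\sigma_R|z_R|\le2^d\|z\|_* .
\end{equation}
Let $\|\cdot\|^*$ be the dual norm, and let $g$ be a standard Gaussian vector in $\R^{\cR}$. The symbol $\Theta$ denotes quantities of the form $e^{Cm\log m}$.

\begin{lemma}\label{test}
There is a function $F$ on $\R^{\cR}$, bounded by $\Theta$ and with Lipschitz constant at most $\Theta$, such that
\[
E\|\nabla F(g)\|^*\le C,\qquad
\sum_R\sigma_R^{-1}E(g_R^3-3g_R)F(g)\ge c\,\frac{m^{(d+1)/2}}{\sqrt{\log m}} .
\]
\end{lemma}

\begin{lemma}\label{poisson}
Let $\xi$ have independent coordinates $\xi_R\sim Z_{\gamma_R}$. If the partial derivatives of $H$ up to order six are bounded by $b$, then
\[
\Big|EH(\xi)-EH(g)-\frac16\sum_R\gamma_RE\partial_R^3H(g)\Big|\le Cb\Big(\sum_R|\gamma_R|\Big)^2 .
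\]
\end{lemma}

Set $H(z)=EF((z+g)/\sqrt2)$. This function and its derivatives up to order six are bounded by $\Theta$. Also $E\|\nabla H(g)\|^*\le C$ and $E\partial_R^3H(g)=2^{-3/2}E(g_R^3-3g_R)F(g)$.

Take $m=\lfloor c\log n/\log\log n\rfloor$, with $c$ so small that every $\Theta$ below is at most $n^{1/16}$. Choose a multiple $T_0$ of $\rho^{-2m}$ in $[n^{1/4},2n^{1/4}]$ and let $N=T_0^d$. The cube $[n]^d$ contains $J\ge cn^{3d/4}$ disjoint cubes of side $2T_0$. Along each edge of such a cube, lay out adjacent integer intervals, one of length $T_0\rho^{2a}$ for each node of depth $a$, in the order of the gaps. Their total length is at most $2T_0$.

Each cell $R$ now corresponds to a lattice box of volume $N\sigma_R^2$, and these boxes are disjoint. Let $\xi^j_R$ and $g^j_R$ be the standardized sums of $X$ and $G$ over this box in the $j$th cube. Then $\xi_R^j\sim Z_{\gamma_R}$ with $\gamma_R=\gamma/(\sqrt N\sigma_R)$. Every value of $\sqrt NB_{\xi^j-g^j}$ is a sum of $X-G$ over a box, so
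\[
\sqrt N\|\xi^j-g^j\|_*\le2^d\Delta,\qquad\text{where }\Delta=\Delta_n(X,G).
\]
By the two lemmas,
\[
\sqrt N\,|EH(\xi^1)-EH(g^1)|\ge c|\gamma|\frac{m^{(d+1)/2}}{\sqrt{\log m}}-\frac\Theta{\sqrt N}.
\]

Whatever the coupling, the $\xi^j$ are i.i.d., and so are the $g^j$. By Chebyshev's inequality, the averages over $j$ of $\sqrt NH(\xi^j)$, $\sqrt NH(g^j)$ and $\|\nabla H(g^j)\|^*$ are within $1$ of their means, except with probability at most $\Theta N/J=O(n^{-7/8})$. When they are, Taylor's formula gives
\[
c|\gamma|\frac{m^{(d+1)/2}}{\sqrt{\log m}}-3\le\frac{\sqrt N}J\sum_j|H(\xi^j)-H(g^j)|\le C\Delta+\frac{\Theta\Delta^2}{\sqrt N}.
\]
Since $\Theta/\sqrt N\le n^{-1/8}$, this forces $\Delta\ge cm^{(d+1)/2}/\sqrt{\log m}$, which is the stated bound. \qed

\subsection{Proofs of lemmas}

\begin{proof}[Proof of Lemma \ref{quad}]
For a dyadic box $R\ni k$ with sides $2^{a_i}$, write $f_R=f_{k,a}$. Extend $G$ to $\N^d$ and put $\zeta_R=|R|^{1/2}\ip{f_R}{G}$.

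We first check that the covariance matrix of $\zeta$ has bounded operator norm. In one dimension, let $|I|\le|I'|$. The function $f_I$ has sum zero and lives on an interval of length at most $4|I|$ starting in $I$. So $\ip{f_I}{f_{I'}}=0$ unless one of the at most four jumps of $f_{I'}$ lies in that interval, and then the covariance is at most $2(|I|/|I'|)^{1/2}$ in absolute value. Each row thus has boundedly many nonzero entries per scale, and its absolute sum is bounded. The $d$-dimensional matrix is a tensor power of this one.

Expand $w_{k,r}$ and $w_{k,r+1}$ in the $f_{k,a}$. The sum in the lemma becomes the centered version of
\[
\sum_k\sum_{r_2\le|a|<r_1}Sf_{k,a}(x)\sum_{u,u'}c_{u,u'}\ip{f_{k,a+u}}{G}\ip{f_{k,a+u'}}{G},
\]
where $0\le c_{u,u'}\le3$, the vectors $u,u'\in\mathbb Z^d$ have nonnegative coordinate sums, and $a+u,a+u'\ge0$. For fixed $u,u'$, this is a quadratic form in $\zeta$ with one block for each $a$. Different blocks occupy different rows and columns.

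By \eqref{f2}, $Sf_{k,a}(x)=0$ for $k$ outside a box $R_a$ of volume at most $4^d2^{|a|}$. The $(R,R')$ entry of block $a$ is at most $3|R\cap R'\cap R_a|/\sqrt{|R||R'|}$. Hence its squared Hilbert--Schmidt norm is at most
\[
\frac{9|R_a|\max|R\cap R'\cap R_a|}{2^{|a+u|+|a+u'|}}
\le C2^{-\sum_i(u_i+u_i'+\max(0,-u_i,-u_i'))}\le C2^{-(\|u\|_1+\|u'\|_1)/4}.
\]
There are at most $CL^d$ blocks. Summing over $u,u'$, the whole form, as a form in $G$, has operator norm at most $C$ and Hilbert--Schmidt norm at most $CL^{d/2}$. A centered Gaussian quadratic form exceeds $C(\sqrt t\,\|\cdot\|_{HS}+t\|\cdot\|_{op})$ in absolute value with probability at most $2e^{-t}$ (the Gaussian case of Hanson and Wright, 1971). Take $t$ to be a large multiple of $L$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{test}]
Integrals, inner products and $L^1$ norms refer to the uniform probability on $\Omega$.

\smallskip
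\emph{Part I: Haar functions.} Let $h_I$ equal $1$ on the upper half of $I$, $-1$ on the lower half, and $0$ elsewhere. Add the constant function, attached to an extra node $\{0,1\}^m$ of depth $-1$. The tensor products $h_T$ form an orthogonal basis. The level of a product $T$ with depths $a_i'$ is $\sum_i\max(a'_i,0)$.

The coefficient of $h_T$ in $\chi_R$ is zero unless $R\subset T$, is at most $1$ in absolute value, and equals $2^{-d}$ for $T=R$. Moreover $\sum_{R\subset T}\sigma_R\le(1-2\rho)^{-d}\rho^{s'}$ if $T$ has level $s'$. For a cell $R$ of level $s$, let $\Pi_R$ be the orthogonal projection onto the span of $h_R$ and all $h_T$ of level greater than $s$. It follows that
\begin{equation}\label{haar}
\Pi_RB_z=2^{-d}\sigma_Rz_Rh_R+B^R_z,\qquad \|B_z^R\|_\infty\le Cm^d\rho^{s+1}\|z\|_\infty,
\end{equation}
where $B_z^R$ is linear in $z$ and involves only coordinates of level greater than $s$.

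\smallskip
\emph{Part II: Local perturbations of a density.} Let $\ell=\lceil5d\log_2m\rceil$. Call a shape $a$ \emph{interior} if $d\ell\le a_i\le m-d\ell$ for all $i$. Let $E^i_j$ average over the digits after the $j$th in coordinate $i$. For $\mu\ge0$ on $\Omega$ and interior $a$, define, with $0/0=0$,
\[
\mu^\flat=\min_i\Big(\mu\,\frac{\min(E^i_{a_i}\mu,\,E^i_{a_i-\ell}\mu)}{E^i_{a_i}\mu}\Big),\qquad
\bar\mu=E^1_{a_1+d\ell}\cdots E^d_{a_d+d\ell}\,\mu^\flat .
\]
Given $x$, choose $x'$ uniformly subject to each $x'_i$ first differing from $x_i$ at digit $a_i+1$. Let $\theta(x)$ be the expected minimum of $\bar\mu$ over the $2^d$ points of $\prod_i\{x_i,x_i'\}$. Then $0\le\theta\le\bar\mu$, and $\theta$ depends on the same digits as $\bar\mu$. For cells $R$ of shape $a$, set
\[
\tau_R=\tau_R(\mu)=h_R\,\theta\,\mu^\flat/\bar\mu,\qquad n_R=\ip{\tau_R}{h_R}=\int_R\theta .
\]
We claim the following, with sums over the cells of shape $a$.
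\begin{itemize}
\item[(a)] $|\tau_R|\le\mu\one_R$, $\int\tau_R=0$, and $\sum_R\|\tau_R(\mu)-\tau_R(\mu')\|_1\le C\|\mu-\mu'\|_1$.
\item[(b)] If $T$ has level at most $|a|$ and shape $a'\ne a$, then $\sum_R\ip{\tau_R}{h_T}^2\le2^{-\ell}(\int_T\mu)^2$.
\item[(c)] $\sum_Rn_R\ge\int\mu-C\sum_i\epsilon_i(a_i)$, where $\epsilon_i(j)=\|E^i_{j+d\ell}\mu-E^i_{j-d\ell}\mu\|_1$.
\end{itemize}

Exchanging $x_i$ and $x'_i$ preserves the minimum and reverses $h_R$. So $\theta h_R$ integrates to zero in each coordinate separately, and $\int\tau_R=\int\theta h_R=0$. For the Lipschitz bound in (a), note that minima and averages are Lipschitz in $L^1$. The two quotients are handled by the inequality
\[
\|up/\mathsf Eu-u'p'/\mathsf Eu'\|_1\le\|p-p'\|_1+2\|u-u'\|_1,
\]
valid for a conditional expectation $\mathsf E$, functions $u,u'\ge0$, and $\mathsf E$-measurable $0\le p\le\mathsf Eu$, $0\le p'\le\mathsf Eu'$.

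In (b), $a'_i<a_i$ for some $i$. If $a'_j<a_j+d\ell$ for all $j$, then $\ip{\tau_R}{h_T}=\ip{\theta h_R}{h_T}=0$ by integration in coordinate $i$. Otherwise $\max(a'_i,0)\le a_i-\ell$ for some $i$. Since $E^i_{a_i}\mu^\flat\le E^i_{a_i-\ell}\mu$, we then have
\[
|\ip{\tau_R}{h_T}|\le\int_{R\cap T}\mu^\flat\le2^{-\ell}\int_T\mu .
\]
As $\sum_R|\ip{\tau_R}{h_T}|\le\int_T\mu$, (b) follows.

For (c), both $\|\mu-\mu^\flat\|_1$ and $\|\bar\mu-E^1_{a_1}\cdots E^d_{a_d}\mu\|_1$ are at most $C\sum_i\epsilon_i(a_i)$. If $x$ is uniform on $R$, so is each of the $2^d$ points in the minimum, and $E^1_{a_1}\cdots E^d_{a_d}\mu$ is constant on $R$. This gives (c).

\smallskip
\emph{Part III: A sequence of densities.} Let $\varphi(t)=e^{-1/2}t-\sin t$. Under the standard normal law, $\varphi$ and $\varphi'$ have mean zero and $\varphi'''$ has mean $e^{-1/2}$. Let $\lambda=\varepsilon(m^{d-1}\log m)^{-1/2}$ for a small constant $\varepsilon$, and let $\cR_s$ be the set of cells of level $s$ and interior shape. Define $\mu_0=1$ and, for $1\le s\le dm$,
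\[
\mu_s=\Big(\mu_{s-1}+\lambda\sum_{R\in\cR_s}\varphi'(z_R)\tau_R\Big)_+,\qquad \tau_R=\tau_R(\mu_{s-1}).
\]
For $R\in\cR_s$, $\tau_R$ and $n_R$ depend only on coordinates of level less than $s$. By (a), the masses $\int\mu_s$ are nondecreasing. Denote the last one by $\mathfrak m$. Also $\mu_s\le\Theta$. In the rest of the proof, sums over $R$ run over $\bigcup_s\cR_s$.

Take $z=g$ and write $\mu_s=\mu_{s-1}(1+f_s)_+$. Given the lower levels, $f_s(x)$ is a sum of at most $m^{d-1}$ independent centered terms bounded by $2\lambda$. Its conditional variance is at most $4\varepsilon^2/\log m$. For small $\varepsilon$, Hoeffding's inequality bounds the conditional mean of $(1+f_s)_-$ by $m^{-4}$. Hence $E\mathfrak m\le2$. Let $\Ent\mu=\int\mu\log\mu$. From $y\log y\le(y-1)+(y-1)^2$ and $\log\mu_{s-1}\le Cm\log m$, we get
\[
E\Ent\mu_s\le E\Ent\mu_{s-1}+Cm^{-2}+8\varepsilon^2/\log m .
\]
So $E\Ent\mu_s\le C\varepsilon^2m/\log m$ for all $s$, when $m$ is large.

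For $\mu=\mu_{s-1}$, the numbers $\Ent E^i_j\mu$ increase with $j$ and lie in $[0,\Ent\mu]$. Pinsker's inequality therefore gives $\sum_j\epsilon_i(j)^2\le4d\ell\,\mathfrak m\Ent\mu$, and the Cauchy--Schwarz inequality gives $E\sum_j\epsilon_i(j)\le C\varepsilon m$. At a given level, each value of $a_i$ occurs in at most $m^{d-2}$ shapes. Summing (c) over all interior shapes and fixing $\varepsilon$ small, we obtain
\begin{equation}\label{mass}
\sum_REn_R\ge(m-2d\ell)^d-C\varepsilon m^d\ge m^d/2 .
\end{equation}

Next let $\Phi=\lambda\sum_R\varphi'(g_R)\Pi_R\tau_R$. Without the projections, this sum would be $\mu_{dm}-1$ minus the nonnegative corrections caused by taking positive parts. These have total mass $\mathfrak m-1$, so the $L^1$ norm would be at most $2\mathfrak m$. For each pair of shapes $a,a'$ as in (b), the component removed by the projections has expected $L^1$ norm
\[
\lambda E\sum_{T\text{ of shape }a'}\Big|\sum_{R\text{ of shape }a}\varphi'(g_R)\ip{\tau_R}{h_T}\Big|\le2\cdot2^{-\ell/2}E\mathfrak m ,
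\]
by conditional independence and (b). There are at most $(m+1)^{2d}$ pairs. Thus
\begin{equation}\label{Phi}
E\|\Phi\|_1\le C .
\end{equation}

\smallskip
\emph{Part IV: The test function.} Define
\[
F_0(z)=\lambda\sum_R\Big[2^{-d}\sigma_Rn_R\varphi(z_R)+\varphi'(z_R)\ip{\tau_R}{B_z^R}\Big].
\]
At $z=g$, the second term in the bracket is a sum of coordinates $g_{R'}$, each multiplied by a factor independent of it. It is therefore orthogonal to every $g_{R''}^3-3g_{R''}$. The first term is orthogonal to $g_{R''}^3-3g_{R''}$ unless $R''=R$. By \eqref{mass},
\[
\sum_{R''\in\cR}\sigma_{R''}^{-1}E(g_{R''}^3-3g_{R''})F_0(g)=2^{-d}e^{-1/2}\lambda\sum_REn_R\ge c\,\frac{m^{(d+1)/2}}{\sqrt{\log m}} .
\]

All the functions involved are locally Lipschitz. At almost every $z$ with $\|z\|_\infty\le m+1$, let a dot denote differentiation in a direction $\zeta$ with $\|\zeta\|_*\le1$. By (a) and \eqref{coord},
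\[
\|\dot\mu_s\|_1\le Cm^d\big(\|\dot\mu_{s-1}\|_1+\mathfrak m\rho^{-s}\big).
\]
Induction gives $\|\dot\mu_s\|_1\le Cm^d\mathfrak m\rho^{-s}$, and hence $\sum_{R\in\cR_s}\|\dot\tau_R\|_1\le Cm^{2d-1}\mathfrak m\rho^{1-s}$. By \eqref{haar},
\[
\dot F_0=\ip{\Phi}{B_\zeta}+\lambda\sum_R\Big[2^{-d}\sigma_R\dot n_R\varphi(z_R)+\varphi'(z_R)\ip{\dot\tau_R}{B^R_z}+\varphi''(z_R)\zeta_R\ip{\tau_R}{B_z^R}\Big],
\]
with $\Phi$ evaluated at $z$. Each level contributes at most $Cm^{2d+1}\rho\,\mathfrak m$ to the last sum. So $\|\nabla F_0\|^*\le\|\Phi\|_1+C\mathfrak m\le\Theta$ on this cube.

Let $F(z)=F_0(z)\min\{1,(m+1-\|z\|_\infty)_+\}$. It is bounded and Lipschitz with constants $\Theta$. Since $|F_0(z)|\le\Theta(1+\|z\|_\infty)$ and $P(\|g\|_\infty>m)\le2^{dm+1}e^{-m^2/2}$, the cutoff changes our estimates by $o(1)$. The lemma now follows from \eqref{Phi}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{poisson}]
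As in Fang, Luo and Shao (2019), we use the Stein identity
\[
EZ_\gamma f(Z_\gamma)=\gamma^{-1}E[f(Z_\gamma+\gamma)-f(Z_\gamma)].
\]
Let $\xi(t)=\sqrt t\,\xi+\sqrt{1-t}\,g$ with $\xi$ and $g$ independent, and let $\mathbf e_R$ be the coordinate vectors. Combining the identity with its Gaussian counterpart,
\begin{align*}
\frac d{dt}EH(\xi(t))&=\frac12\sum_RE\Big[\frac{\partial_RH(\xi(t)+\sqrt t\gamma_R\mathbf e_R)-\partial_RH(\xi(t))}{\sqrt t\gamma_R}-\partial_R^2H(\xi(t))\Big]\\
&=\frac{\sqrt t}4\sum_R\gamma_RE\partial_R^3H(\xi(t))+O\Big(b\sum_R\gamma_R^2\Big).
\end{align*}
The first line, applied to $\partial_R^3H$, shows that $E\partial_R^3H(\xi(t))=E\partial_R^3H(g)+O(b\sum_{R'}|\gamma_{R'}|)$. Integrate over $t\in[0,1]$.
\end{proof}

\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Ambrosio, L., Gigli, N. and Savar\'e, G. (2008). \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed. Birkh\"auser.
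\item B\'artfai, P. (1966). Die Bestimmung der zu einem wiederkehrenden Prozess geh\"orenden Verteilungsfunktion aus den mit Fehlern behafteten Daten einer einzigen Realisation. \emph{Studia Sci. Math. Hungar.} {\bf1}, 161--168.
\item Beck, J. (1985). Lower bounds on the approximation of the multivariate empirical process. \emph{Z. Wahrsch. Verw. Gebiete} {\bf70}, 289--306.
\item Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} {\bf178}, 827--860.
\item Castelle, N. (2009). Improvement of two Hungarian bivariate theorems. arXiv:0906.3952.
\item Chatterjee, S. (2012). A new approach to strong embeddings. \emph{Probab. Theory Related Fields} {\bf152}, 231--264.
\item Einmahl, U. (1989). Extensions of results of Koml\'os, Major, and Tusn\'ady to the multivariate case. \emph{J. Multivariate Anal.} {\bf28}, 20--68.
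\item Fang, X., Luo, L. and Shao, Q.-M. (2019). Skewness correction in tail probability approximations for sums of local statistics. arXiv preprint.
\item Hal\'asz, G. (1981). On Roth's method in the theory of irregularities of point distributions. In \emph{Recent Progress in Analytic Number Theory}, Vol. 2, 79--94. Academic Press.
\item Hanson, D. L. and Wright, F. T. (1971). A bound on tail probabilities for quadratic forms in independent random variables. \emph{Ann. Math. Statist.} {\bf42}, 1079--1083.
\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete} {\bf32}, 111--131; {\bf34}, 33--58.
\item Ledoux, M., Nourdin, I. and Peccati, G. (2015). Stein's method, logarithmic Sobolev and transport inequalities. \emph{Geom. Funct. Anal.} {\bf25}, 256--306.
\item Lyons, T. J. and Zheng, W. (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result. \emph{Ast\'erisque} {\bf157--158}, 249--271.
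\item Massart, P. (1989). Strong approximation for multivariate empirical and related processes, via KMT constructions. \emph{Ann. Probab.} {\bf17}, 266--291.
\item Otto, F. and Villani, C. (2000). Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} {\bf173}, 361--400.
\item Rio, E. (1993). Strong approximation for set-indexed partial sum processes via KMT constructions I. \emph{Ann. Probab.} {\bf21}, 759--790.
\item Rio, E. (2009). Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} {\bf45}, 802--817.
\item Sakhanenko, A. I. (1984). Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed. \emph{Trudy Inst. Mat.} {\bf3}, 4--49.
\item Smolyak, S. A. (1963). Quadrature and interpolation formulas for tensor products of certain classes of functions. \emph{Dokl. Akad. Nauk SSSR} {\bf148}, 1042--1045.
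\item Tusn\'ady, G. (1977). A remark on the approximation of the sample DF in the multidimensional case. \emph{Period. Math. Hungar.} {\bf8}, 53--55.
\end{list}

\end{document}
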